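\documentclass[11pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsmath,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\ord}{ord}
\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}\newcommand{\cF}{\mathcal F}\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Universality with polynomial frequencies]{Universality of general Dirichlet series with polynomial frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

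\begin{abstract}
We prove that the Dirichlet series $\sum_{n\geq1}Q(n)e^{i\omega n}P(n)^{-s}$ is strongly universal with respect to vertical translations for every real polynomial $P$, positive on the positive integers, which is not of the form $c(X+\rho)^d$ with $\rho$ rational. No linear independence of the numbers $\log P(n)$ is assumed. The theorem holds jointly for several polynomials, and for much more general coefficients. It applies, for instance, to the spectral zeta function of every sphere of dimension at least two. We also determine exactly which families of Hurwitz zeta functions with irrational parameters are jointly strongly universal, and we show that these families are jointly universal with Dirichlet $L$-functions.
\end{abstract}

\maketitle

\section{Introduction}
Consider a general Dirichlet series
\[
D(s)=\sum_{n\geq1}a_ne^{-\lambda_ns},
\]
with partial sums $D_N$ and abscissas of convergence and absolute convergence $\sigma_c(D)$ and $\sigma_a(D)$. If $K\subset\C$ is compact, we write $\|\cdot\|_K$ for the uniform norm on $K$, and $A(K)$ for the continuous functions on $K$ that are holomorphic inside $K$.

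Such a series can be universal in two ways. Its partial sums may approximate every element of $A(K)$. Series of this kind were constructed in \cite{B1,ABGM} for $\lambda_n=\log n$, and by Mouze \cite{Mou} for every frequency with $\lambda_{n+1}-\lambda_n\to0$. Or its vertical translates may do so, as Voronin \cite{Vor} discovered for the Riemann zeta function and zero-free targets. In the first theory the coefficients are at our disposal, and the arithmetic of the frequency plays no role. In the second the series is given. Only the phases $e^{-i\lambda_n\tau}$ move, and they obey every rational linear relation between the $\lambda_n$. This paper is about that obstacle.

Functions $D_1,\dots,D_r$ are called \emph{jointly strongly universal} in vertical strips $\Omega_1,\dots,\Omega_r$ if, for all compact sets $K_j\subset\Omega_j$ with connected complement, all $f_j\in A(K_j)$ and all $\eps>0$, the set
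\[
\{\tau>0:\ \|D_j(\cdot+i\tau)-f_j\|_{K_j}<\eps\ \text{ for }1\leq j\leq r\}
\]
has positive lower density. For $r=1$ we omit the word ``jointly''.

The classical proofs obtain independent phases either from Euler products or from the assumption that the $\lambda_n$ are linearly independent over $\Q$; see the survey \cite{Mat}. Under this assumption Laurin\v cikas, Schwarz and Steuding \cite{LSS}, Bayart \cite{B2}, and Bayart and Kouroupis \cite{BK} proved strong universality for large classes of series. The main examples in \cite{B2,BK} have frequency $\lambda_n=\log P(n)$, with $P$ a polynomial. But the assumption fails for very simple polynomials. Every monic quadratic $P\in\Z[X]$ satisfies $P(n)P(n+1)=P(n+P(n))$. For $P=X(X+1)$, the first $N$ frequencies span a space of dimension only $O(N/\log N)$.

The difficulty already appears for the Hurwitz zeta function $\zeta(s,\alpha)=\sum_{n\geq0}(n+\alpha)^{-s}$. Its strong universality for transcendental $\alpha$ is due to Bagchi \cite{Bag} and Gonek \cite{Gon}, and Gonek conjectured it for algebraic irrational $\alpha$. Weaker forms are proved in \cite{SS,And,Mine}. (A proof was announced in \cite{Note}, but \cite{And,Mine} treat the question as open.) Joint universality is known for algebraically independent parameters \cite{Nak}, for certain pairs of dependent transcendental parameters \cite{Mi2}, and for $\zeta(s)$ together with $\zeta(s,\alpha)$, $\alpha$ transcendental \cite{Mi1}. For certain algebraic parameters, joint denseness in $\{\Re s>1\}$ is proved in \cite{LM}.\\

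We remove the independence assumption for polynomial frequencies. Let $P\in\R[X]$ have degree $d\geq1$ and be positive on $\N=\{1,2,\dots\}$, and suppose that $P$ is not of the form $c(X+\rho)^d$ with $\rho\in\Q$. We show that, for every nonzero polynomial $Q$ and every real $\omega$,
\[
\sum_{n\geq1}\frac{Q(n)e^{i\omega n}}{P(n)^s}\quad\text{is strongly universal in}\quad\Big\{\frac{\deg Q+1/2}{d}<\Re s<\frac{\deg Q+1}{d}\Big\}.
\]
This is a case of Theorem \ref{main}, which allows several polynomials and general coefficients. It covers, among others:
\begin{enumerate}[(a)]
\item $\sum(n^2+1)^{-s}$, $\sum(n^3+2)^{-s}$ and $\sum (n^2+\pi n+e)^{-s}$, jointly;
\item the spectral zeta functions of the spheres $S^N$, $N\geq2$, where almost every frequency depends on the preceding ones;
\item the series of \cite[Corollary 1.2]{BK}, with the independence hypothesis replaced by the above condition on $P$.
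\end{enumerate}
Some condition on $P$ is needed, because $\zeta(s)$ is not strongly universal.\\

We then settle the joint problem for Hurwitz zeta functions with arbitrary irrational parameters in $(0,1)$. They are jointly strongly universal if and only if they satisfy no linear relation of the type
\[
2^s\zeta(s,\alpha)=\zeta\big(s,\tfrac\alpha2\big)+\zeta\big(s,\tfrac{\alpha+1}2\big),
\]
and in that case Dirichlet $L$-functions may be added to the family (Theorem \ref{hurwitz}). In particular any two distinct parameters will do. The case of one function contains the statement conjectured by Gonek.\\

We use Bagchi's probabilistic framework, adapted to dependent frequencies as in \cite{Mine}. As in Cassels \cite{Cas}, large prime factors provide some free phases. Prescribing these phases disturbs infinitely many other terms, and the main point is to control this disturbance. We prescribe about $x^\theta$ phases up to $x$, at randomly chosen places, and prove that the disturbance has size $x^{\theta-\eta}$. It can therefore be cancelled by a thinner set of phases, whose own disturbance is smaller again. After finitely many rounds it is negligible. The target function is produced by a form of the simultaneous approximation theorem of \cite{ABGM,Mou}.

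Section \ref{s2} contains the preparatory lemmas and the universality theorem. In Section \ref{s3}, Subsection \ref{s31} treats a single series and Subsection \ref{s32} treats Hurwitz zeta functions.

\section{Universal polynomial Dirichlet series}\label{s2}

By a \emph{polynomial Dirichlet series} we mean a series $D(s)=\sum_{n\geq1}a_nP(n)^{-s}$, where $P\in\R[X]$ has degree $d\geq1$ and is positive on $\N$, and $|a_n|=n^{\kappa+o(1)}$ for some real $\kappa$. We put
\[
\Omega(D)=\{s:\ 1/2<d\Re s-\kappa<1\}.
\]
Fix such series $D_1,\dots,D_r$, with data $P_j,d_j,a_{j,n},\kappa_j$. We shall use two hypotheses.
\begin{enumerate}[(H1)]
\item No $P_j$ is of the form $c(X+\rho)^d$ with $\rho\in\Q$.
\item For $i\neq j$ there is no identity $P_j(uX+v)=\gamma P_i(X)^k$ with $\gamma,u>0$, $k\in\N$, and $un+v\in\N$ for infinitely many $n\in\N$.
\end{enumerate}
Constants implied by $\ll$ and $O$ may depend on the series.

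\subsection{The random model}
We say that $D$ is \emph{approximable in mean} on a vertical strip $\Omega\subset\Omega(D)$ if it continues meromorphically to a right half-plane containing $\Omega$, has no pole in $\Omega$, and satisfies, for every compact $K\subset\Omega$,
\[
\lim_{N\to\infty}\limsup_{T\to\infty}\frac1T\int_0^T\|(D-D_N)(\cdot+i\tau)\|_K^2\,d\tau=0 .
\]
Here $D_N$ is the partial sum. The first two lemmas are standard.

\begin{lemma}\label{mean}
A polynomial Dirichlet series $D$ is approximable in mean
\begin{enumerate}[(a)]
\item on $\Omega(D)$, if $a_n=Q(n)e^{i\omega n}$ with $Q\in\C[X]\setminus\{0\}$ and $\omega\in\R$;
\item on $\Omega(D)\cap\{\Re s>(\sigma_c(D)+\sigma_a(D))/2\}$, in all cases.
\end{enumerate}
\end{lemma}

\begin{proof}
By the submean inequality it is enough to bound the mean square of $D-D_N$ on vertical lines, locally uniformly. In case (b), Landau's theorem \cite[Theorem 3.4]{BK} says that for large $N$ this mean square tends to $\sum_{n>N}|a_n|^2P(n)^{-2\Re s}$, uniformly on smaller half-planes.

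For (a), put $z=ds-\kappa$, where $\kappa=\deg Q$. Let $\delta>0$ be small, $\frac12+\delta\leq\Re z\leq1$, $\Im s\asymp T$ and $Y=T^{1+\delta}$. The function $f(x)=Q(x)P(x)^{-s}$ satisfies $f^{(k)}(x)\ll_k x^{-\Re z}(T/x)^k$ for $x\geq Y$. Let $\iota=1$ if $\omega\in2\pi\Z$, and $\iota=0$ otherwise. The measure $\sum_{n\in\Z}e^{i\omega n}\delta_n-\iota\,dx$ has bounded primitives of all orders. Integrating by parts $k\geq2/\delta$ times, we find that
\[
D(s)-\sum_{n\leq Y}a_nP(n)^{-s}-\iota\int_Y^\infty f(x)\,dx
\]
continues to $\Re z>0$ and is $O(Y^{-1/2})$ in our range. Since $Q=c'P'P^{(\kappa+1)/d-1}+O(x^{\kappa-1})$ for a constant $c'$, the integral continues to $\Re z>0$, $z\neq1$, and is $O(Y^{1/2}/T+Y^{-1/2})$. Finally, the mean value theorem of Montgomery and Vaughan \cite{MV} bounds the mean square of $\sum_{N<n\leq Y}a_nP(n)^{-s}$ by a constant times
\[
\sum_{N<n\leq Y}n^{-1-2\delta}(1+n/T)\ll N^{-2\delta}+T^{-\delta}.\qedhere
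\]
\end{proof}

Let $G\subset\R_{>0}$ be the multiplicative group generated by $\Q_{>0}$ and all the $P_j(n)$, with the discrete topology. Its dual $\widehat G$ is a compact metrizable group, with Haar probability measure $\PP$. If $D$ is a polynomial Dirichlet series whose values $P(n)$ lie in $G$, put
\[
D(s,\chi)=\sum_{n\geq1}a_n\chi(P(n))P(n)^{-s}\qquad(\chi\in\widehat G),
\]
summed in blocks $2^l\leq n<2^{l+1}$. The $\chi(P(n))$ are orthonormal for large $n$. So on a compact subset of $\Omega(D)$ the expected uniform norms of the blocks decay geometrically, and the series converges uniformly almost surely. Let $\chi_\tau(g)=g^{-i\tau}$.

\begin{lemma}\label{limit}
Consider finitely many such series $D$, each approximable in mean on a strip containing a compact set $K_D$. If $\tau$ is uniform in $[0,T]$, then $(\chi_\tau,(D(\cdot+i\tau))_D)$ converges in law to $(\chi,(D(\cdot,\chi))_D)$ in $\widehat G\times\prod_DC(K_D)$ as $T\to\infty$.
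\end{lemma}

\begin{proof}
The mean of $g^{-i\tau}$ tends to $0$ for $g\neq1$, so $\chi_\tau$ converges in law to $\chi$. This proves the statement for partial sums, which are continuous functions of $\chi_\tau$. Now apply \cite[Theorem 3.2]{Bil}.
\end{proof}

\subsection{Free phases and their relations}
We assume (H1) and (H2) for the rest of this section. The next lemma attaches prime factors to the real numbers $P_j(n)$.

\begin{lemma}\label{val}
There exist $p_0$ and polynomials $F_1,\dots,F_r\in\Z[X]$, each with at least two distinct complex roots and no root in $\N$, with the following properties.
\begin{enumerate}[(a)]
\item For each prime $p>p_0$ there is a homomorphism $v_p:G\to\Z$ such that $v_p(P_j(n))=\ord_pF_j(n)$ for all $j,n$.
\item Suppose that all the $P_j$ have degree one. If a prime $p>p_0$ divides $F_j(n)$, there is a homomorphism $w:G\to\Z$, vanishing on $\Q_{>0}$, such that $w(P_j(n))\neq0$ and $|w(P_i(m))|\leq\ord_pF_i(m)$ for all $i,m$.
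\end{enumerate}
\end{lemma}

\begin{proof}
Let $R$ be the $\Q$-algebra generated by the leading coefficients and the complex roots of the $P_j$. Write its field of fractions as $\Q(t_1,\dots,t_e,\vartheta)$, where $t=(t_1,\dots,t_e)$ is a transcendence basis. Since $\vartheta$ is a simple root of its minimal polynomial over $\Q(t)$, it extends to a holomorphic function near the point $t\in\C^e$. So do the generators of $R$, and evaluation at any $t'$ near $t$ is an algebra homomorphism $\phi:R\to\C$. It takes algebraic values if $t'\in\Q(i)^e$.

Algebraic generators give constant functions. Transcendental ones give nonconstant functions, which are nonreal on a dense open set. We can therefore choose $t'\in\Q(i)^e$ so that leading coefficients stay nonzero, distinct roots stay distinct, irrational roots stay irrational, and no root falls in $\N$. Then $\phi$ induces a homomorphism $G\to k^*$, where $k$ is a Galois number field containing $\phi(R)$.

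Let $F_j\in\Z[X]$ be a nonzero integer multiple of $N_{k/\Q}(\phi P_j)$. By (H1), $\phi P_j$ has two distinct roots or an irrational root, so $F_j$ has two distinct roots. For large $p$, the map $v_p=\ord_p\circ N_{k/\Q}\circ\phi$ gives (a).

For (b), write $\phi P_j=c'_j(X+\alpha'_j)$. Let $p_0$ be so large that, at the primes of $k$ above $p>p_0$, the $\alpha'_j$ are integral, while the $c'_j$ and the differences of distinct conjugates of each $\alpha'_j$ are units. Some prime $\mathfrak p$ above $p$ divides $n+\alpha'_j$. Choose an automorphism $g$ of $k$ that moves $\alpha'_j$. Then $\mathfrak p$ does not divide $n+g\alpha'_j$, so $\mathfrak p'=g^{-1}\mathfrak p$ does not divide $n+\alpha'_j$. Take $w=(\ord_{\mathfrak p}-\ord_{\mathfrak p'})\circ\phi$.
\end{proof}

We enlarge $p_0$ so that each $F_j$ has at most $\deg F_j$ roots modulo any prime $p>p_0$. Put $\beta=e^{-10}$.

\begin{lemma}\label{primes}
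Let $F\in\Z[X]$ have two distinct complex roots. There is a set $\cF\subset\N$ such that, for each $n\in\cF$, $F(n)$ has prime divisors $p_n,q_n$ with
\[
p_n\geq n/\log^4n,\qquad n^\beta\leq q_n\leq n^{1/4},
\]
and such that the following holds. If $x$ is large and $I\subset[x,2x]$ is an interval of length $H\geq x/\log^2x$, then $|\cF\cap I|\gg H/\log x$. Moreover, for every prime $p$, the proportion of $\cF\cap I$ lying in a given class modulo $p$ is $\ll_\eps\min(p,x)^{\eps-1}$.
\end{lemma}

\begin{proof}
Suppose first that $F$ has an irreducible factor $f\in\Z[X]$ of degree at least $2$. Let $\cF$ consist of the large $n$ for which $f(n)$ has such prime divisors. We use Chebyshev's method. The number $\varrho(p^k)$ of roots of $f$ modulo $p^k$ is bounded, and $\sum_{p\leq y}\varrho(p)p^{-1}\log p=\log y+O(1)$; see \cite{Nag}. With $y=x/\log^3x$, the primes $p\leq y$ contribute to $\sum_{n\in I}\log|f(n)|$ at most
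\[
H\log y+O(H+\pi(y)\log x)=(1+o(1))H\log x .
\]
Each term of that sum is at least $(2+o(1))\log x$. So $f(n)$ has a prime divisor larger than $y$ for at least $(\frac12-o(1))H$ values $n\in I$.

The number of prime divisors of $f(n)$ in $((2x)^\beta,x^{1/4}]$ has mean $\mu=\log(1/(4\beta))+o(1)>8$ on $I$, and variance at most $\mu+o(1)$. It therefore vanishes for at most $(\frac18+o(1))H$ values of $n$. Thus $|\cF\cap I|\geq H/4$, and the last assertion follows from the trivial bound $H/p+1$.

Otherwise $F$ has two non-proportional primitive linear factors $f_1,f_2$ with positive leading coefficients. Let $\cF$ consist of the large $n$ for which $p_n=f_1(n)$ is prime and $f_2(n)$ has a prime divisor in $[n^\beta,n^{1/4}]$. Let $a$ be the leading coefficient of $f_1$. For a prime $q\in(x^{1/5},x^{1/4}]$, the condition $q\mid f_2(n)$ places $f_1(n)$ in one reduced class modulo $aq$. By the Bombieri--Vinogradov theorem \cite{IK}, there are $\gg H/\log x$ pairs $(n,q)$ with $n\in I$, $f_1(n)$ prime and $q\mid f_2(n)$. Each $n$ occurs at most five times, which gives the lower bound. The last assertion follows from the Brun--Titchmarsh inequality if $p\leq x^{1/2}$, and from the trivial bound otherwise.
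\end{proof}

For $\nu=(j,n)$ we write $|\nu|=n$, $P_\nu=P_j(n)$ and $F_\nu=F_j(n)$. Apply Lemma \ref{primes} to each $F_j$, obtaining sets $\cF_j$. Call $\nu=(j,n)$ a \emph{candidate} if $n\in\cF_j$, and denote its primes by $p_\nu,q_\nu$. After discarding finitely many candidates, we have $p_\nu>q_\nu>p_0$. A finite set $S$ of candidates is \emph{private} if
\[
p_\nu\nmid F_{\nu'}\quad\text{for all distinct }\nu,\nu'\in S .
\]

For large $l$, put $J_l=\lceil l/\sqrt{\log l}\rceil$. Cut $[2^l,2^{l+1})$ into $2J_l$ equal intervals, and keep every second one: $I_{l,1},\dots,I_{l,J_l}$. The sets $\{j\}\times(\cF_j\cap I_{l,h})$ are the \emph{cells of level} $l$. Each has $\gg2^l/l^2$ elements.

\begin{lemma}\label{random}
Let $0<\theta<1$, and let $l_0$ be large in terms of $\theta$. Let $L>l_0$, and let $0\leq\theta_l\leq\theta$ for $l_0\leq l<L$. There is a random private set $\cA$, consisting of exactly $\lfloor2^{l\theta_l}\rfloor$ elements from each cell of level $l$ for $l_0\leq l<L$, such that for every set $S$ of elements of these cells
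\[
\operatorname{Prob}(S\subset\cA)\leq\prod_{\nu\in S}|\nu|^{\theta_{l(\nu)}-1}\log^3|\nu| .
\]
Here $l(\nu)$ is the level of $\nu$.
\end{lemma}

\begin{proof}
Go through the cells by increasing level and draw the elements one at a time. Each $\nu'$ is drawn uniformly among the elements of its cell satisfying $p_\nu\nmid F_{\nu'}$ and $p_{\nu'}\nmid F_\nu$ for all previously drawn $\nu$.

Fix $\eps>0$ with $\theta+3\eps<1$, and consider a draw at level $l$. By Lemma \ref{primes}, the first condition excludes a proportion $\ll|\nu|^{2\eps-1}$ of the cell for each earlier $\nu$. So does the second, since $F_\nu$ has $O(1)$ prime divisors of size at least $2^l/\log^4(2^l)$. The total proportion excluded is $\ll\sum_{l'\geq l_0}l'2^{l'(\theta-1+2\eps)}$, which is below $1/2$ for large $l_0$.

Given the past, a fixed element is thus drawn at a fixed step with probability $\ll l^22^{-l}$. Summing over the steps at which the elements of $S$ may be drawn gives the result.
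\end{proof}

The following estimate is the heart of the proof. It saves a power over the exponent $2\theta$. Put $c_0=\beta/20$.

\begin{lemma}\label{coll}
Let $1/2<\theta<1$ and $B\geq1$. Let $\cA$ be a random private set such that
\[
\operatorname{Prob}(S\subset\cA)\leq\prod_{\nu\in S}B|\nu|^{\theta-1}\log^3|\nu|
\]
for all finite sets $S$ of candidates. Let $\Gamma$ be the group generated by the $P_\nu$, $\nu\in\cA$. Let $R_j(M)$ be the number of pairs of integers $m,m'\in[M,2M)$ with $(j,m),(j,m')\notin\cA$ and $P_j(m)/P_j(m')\in\Gamma$. Then
\[
\EE R_j(M)\ll_{B,\theta,\eps}M^{2\theta-c_0\min(2\theta-1,\,2-2\theta)+\eps}.
\]
\end{lemma}

\begin{proof}
We may suppose that $M$ is large. The letter $\eps$ denotes an arbitrarily small positive number, which may change from line to line. Recall that an integer of size $M^{O(1)}$ has $o(\log M)$ distinct prime divisors and $\ll M^\eps$ divisors. Write $\Pi(S)=\prod_{\nu\in S}|\nu|$.

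A \emph{pattern} of $m\in[M,2M)$ is a pair $\pi=(S,(k_\nu)_{\nu\in S})$, where $S$ is a private set not containing $(j,m)$, the $k_\nu$ are positive integers, and $\prod_Sp_\nu^{k_\nu}$ divides $F_j(m)$. We put $P^\pi=\prod_SP_\nu^{k_\nu}$. For a pattern,
\[
|S|=o(\log M),\qquad \Pi(S)\ll M^\eps\prod_{\nu\in S}p_\nu\ll M^{O(1)}.
\]
We shall use three elementary counts.
\begin{enumerate}[(i)]
\item \emph{Each $m$ has $\ll M^\eps$ patterns.} Indeed, a given prime $p$ equals $p_\nu$ for only $O(\log^4p)$ candidates.
\item \emph{There are $\ll y^{1+\eps}$ sets $S$ of candidates with $\Pi(S)\leq y$.} Their number is at most $y^{1+\eps}\prod_\nu(1+|\nu|^{-1-\eps})$.
\item \emph{Each $S$ belongs to $\ll M^\eps$ patterns in all.} The number of exponent vectors with $\prod_Sp_\nu^{k_\nu}\leq M^C$ is at most $M^{C\eps}\prod_S(p_\nu^\eps-1)^{-1}\ll M^{C\eps}$.
\end{enumerate}

Let $(m,m')$ be counted by $R_j(M)$. Separate the positive and negative exponents in $P_j(m)/P_j(m')$, and apply $v_{p_\nu}$ for $\nu\in\cA$. Since $\cA$ is private, we get patterns $\pi$ of $m$ and $\pi'$ of $m'$, on disjoint subsets $S,S'$ of $\cA$, such that
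\begin{equation}\label{rel}
P_j(m)/P^{\pi}=P_j(m')/P^{\pi'}.
\end{equation}
By symmetry we may assume $\Pi(S')\leq\Pi(S)$. For given $S$ and $S'$, the probability that both lie in $\cA$ is then $\ll M^\eps\Pi(S')^{2\theta-2}$.

By (i) there are $\ll M^{1+\eps}$ choices for $(m,\pi)$. Fix one, and let $N(y)$ be the number of pairs $(m',\pi')$ satisfying \eqref{rel} with $y\leq\Pi(S')<2y$. We claim that, uniformly in $(m,\pi)$,
\begin{equation}\label{N}
N(y)\ll\begin{cases}yM^\eps&\text{if }y\leq M^{1-c_0},\\ M^{1-c_0}&\text{if }M^{1-c_0}<y\leq M^{1+c_0},\\ M^{1+\eps}&\text{if }y>M^{1+c_0}.\end{cases}
\end{equation}
The lemma follows by summing $M^{1+\eps}y^{2\theta-2}N(y)$ over $O(\log M)$ dyadic values of $y$. Indeed, the first two ranges give $M^{2\theta-c_0(2\theta-1)+\eps}$, and the third gives $M^{2\theta-c_0(2-2\theta)+\eps}$.

The first bound in \eqref{N} follows from (ii) and (iii), because $\pi'$ determines $m'$. The third follows from (i). In the middle range we distinguish two cases.

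\smallskip\noindent\emph{Case 1: $S'$ contains an element $\nu_0=(i,n)$ with $n>M^{3/4}$.}
The rest of the pattern can be chosen in $\ll M^{1/4+c_0+\eps}$ ways, and $k=k_{\nu_0}$ is bounded. After fixing these data and $i$, the point $(m',n)$ lies on a curve
\[
P_j(X)=\gamma P_i(Y)^k\qquad(\gamma>0)
\]
of bounded degree, inside a square of side $2M^{1+c_0}$. By the theorem of Bombieri and Pila \cite{BP}, an absolutely irreducible plane curve of degree $e\geq2$ has $\ll_{e,\eps}Z^{1/e+\eps}$ integer points in a square of side $Z$. So the nonlinear components contain $\ll M^{(1+c_0)/2+\eps}$ of our points.

Suppose that a linear component contains two of our points. Since $P_i$ and $P_j$ are increasing for large arguments, its equation is $X=uY+v$ with $u,v\in\Q$ and $u>0$. It therefore contains infinitely many points of $\N^2$, and $P_j(uY+v)=\gamma P_i(Y)^k$. By (H2) we have $i=j$. Hence $k=1$, and $Y\mapsto uY+v$ permutes the roots of $P_j$. If this map is not the identity, its only possible periodic point is a rational fixed point, which contradicts (H1). If it is the identity, then $\nu_0=(j,m')$, which is excluded in a pattern. So each linear component contains at most one of our points, and Case 1 contributes $\ll M^{3/4+3c_0/2+\eps}$.

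\smallskip\noindent\emph{Case 2: every $\nu\in S'$ has $|\nu|\leq M^{3/4}$.}
Then $S'$ has a subset $T$ with $M^{1/4}\leq\Pi(T)\leq M^{3/4}$. Put $E=\prod_{\nu\in S}|F_\nu|\ll M^{O(1)}$. Let $q(T)$ be the product of the distinct primes $q_\nu$, $\nu\in T$, that do not divide $E$. Applying $v_{q_\nu}$ to \eqref{rel} shows that $q(T)$ divides $F_j(m')$. By privacy, $q(T)\prod_Tp_\nu$ is a squarefree divisor of $F_j(m')$. For given $T$, the number of possible $m'$ is therefore
\[
\ll M^\eps\Big(\frac{M}{\Pi(T)q(T)}+1\Big).
\]
By (ii), the terms $1$ contribute $\ll M^{3/4+\eps}$. For the others we use Rankin's trick, with $\delta=\beta/4$:
\[
\sum_{\Pi(T)\geq M^{1/4}}\frac1{\Pi(T)q(T)}\leq M^{-\delta/4}\sum_T\frac{\Pi(T)^{\delta-1}}{q(T)}
=M^{-\delta/4}\prod_{q\mid E}\Theta_q\prod_{q\nmid E}\Big(1+\frac{\Theta_q-1}{q}\Big).
\]
Here $q$ runs over the primes, and $\Theta_q=\prod_{q_\nu=q}(1+|\nu|^{\delta-1})$. The candidates with $q_\nu=q$ lie in $O(1)$ classes modulo $q$ and satisfy $q\leq|\nu|\leq q^{1/\beta}$. Hence $\log\Theta_q\ll q^{-3/4}\log q$. So the second product is $O(1)$ and the first is $\ll M^\eps$. In view of (i), Case 2 contributes $\ll M^{1-\beta/16+\eps}$. This proves \eqref{N}.
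\end{proof}

\subsection{Two approximation lemmas}
From now on $K$ is a closed rectangle in $\{1/2<\Re z<1\}$. Let $\sigma_-$ and $\sigma_+$ be the least and greatest real parts of its points. The first lemma is a variant of \cite[Theorem 3.1]{ABGM} and \cite[Theorem 2.4]{Mou}. We include a short proof.

\begin{lemma}\label{dens}
Let $g$ be entire, $\theta>\sigma_+$ and $x_0,\eps>0$. There is a finitely supported complex measure $\mu$ on $[x_0,\infty)$ such that
\[
\Big\|g-\int e^{-zx}d\mu(x)\Big\|_K<\eps\qquad\text{and}\qquad\int e^{-\theta x}d|\mu|(x)<\eps .
\]
\end{lemma}

\begin{proof}
Suppose not. By the Hahn--Banach theorem there is a measure $m$ on $K$ with $\int g\,dm\neq0$, such that $\ell(x)=\int e^{-zx}dm(z)$ is $O(e^{-\theta x})$ for $x\geq0$. For $\Re w<\sigma_-$ we have
\[
\int_0^\infty e^{wx}\ell(x)\,dx=\int\frac{dm(z)}{z-w}.
\]
The left side is holomorphic for $\Re w<\theta$, and the right side is holomorphic outside $K$. Together they define an entire function vanishing at infinity, hence zero. So $m$ annihilates the polynomials, and therefore $g$, a contradiction.
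\end{proof}

For a complex measure $\mu$ on $[-1,1]$, put
\[
\cL_l\mu(z)=2^{-lz}\int e^{-zu}d\mu(u),\qquad \mathbf m_l(\mu)=\Big(\int u^kd\mu(u)\Big)_{0\leq k<J_l}.
\]
We write $|\cdot|$ for the maximum norm of a vector.

\begin{lemma}\label{mom}
Let $l$ be large and $J=J_l$.
\begin{enumerate}[(a)]
\item If $\|\mu\|\leq4^l$, then $\|\cL_l\mu\|_K\ll_K2^{-l\sigma_-}(1+|\mathbf m_l(\mu)|)$.
\item Let $\mu_1,\dots,\mu_J$ be positive measures of mass at least $W>0$, carried by subintervals of $[-1,1]$ at mutual distance at least $1/(5J)$. For each $\mathbf m\in\C^J$ there is a unique $y\in\C^J$ with $\mathbf m_l(\sum_hy_h\mu_h)=\mathbf m$, and $|y|\leq60^J|\mathbf m|/W$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), expand $e^{-zu}$ in its Taylor series and note that $4^lC^{J_l}/J_l!\to0$ for every $C$.

For (b), number the intervals from left to right. Let $p$ be a real polynomial of degree less than $J$. Then $\int p\,d\mu_h=\|\mu_h\|p(\xi_h)$ for a point $\xi_h$ of the $h$-th interval, and $|\xi_h-\xi_{h'}|\geq|h-h'|/(5J)$. By Lagrange interpolation, the sum of the absolute values of the coefficients of $p$ is at most
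\[
\max_h|p(\xi_h)|\sum_{h=1}^J\frac{(10J)^{J-1}}{(h-1)!\,(J-h)!}\leq\frac{60^J}{W}\sum_{h=1}^J\Big|\int p\,d\mu_h\Big| .
\]
So the transpose of the real matrix of our system is invertible, with inverse of norm at most $60^J/W$ on $\ell^1$. Duality gives (b).
\end{proof}

\subsection{The universality theorem}
We first prove the result in the random model.

\begin{proposition}\label{supp}
Assume (H1) and (H2). Let $K_j\subset\Omega(D_j)$ be compact, let $f_j$ be entire, and let $\eps>0$. Let $U\subset\widehat G$ be a Borel set with $\PP(U)>0$. Suppose either that $U=\widehat G$, or that all the $P_j$ have degree one and membership of $\chi$ in $U$ depends only on the restriction of $\chi$ to $\Q_{>0}$. Then
\[
\PP\big(\chi\in U\ \text{and}\ \|D_j(\cdot,\chi)-f_j\|_{K_j}<\eps\ \text{for all }j\big)>0 .
\]
\end{proposition}

\begin{proof}
Let $c_j$ be the leading coefficient of $P_j$. For $\nu=(j,n)$ put
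\[
x_\nu=(P_\nu/c_j)^{1/d_j}=n+O(1),\qquad b_\nu=a_{j,n}x_\nu^{-\kappa_j},
\]
so that $|b_\nu|=n^{o(1)}$. With $z=d_js-\kappa_j$ we have $D_j(s,\chi)=c_j^{-s}Z_j(z,\chi)$, where
\[
Z_j(z,\chi)=\sum_{n\geq1}b_{(j,n)}\chi(P_j(n))x_{(j,n)}^{-z}.
\]
It is thus enough to show, for a rectangle $K$ as above and entire functions $g_j$, that
\[
\mathcal E=\{\chi\in U:\ \|Z_j(\cdot,\chi)-g_j\|_K<\eps\ \text{for all }j\}
\]
has positive measure. If $2^l\leq|\nu|<2^{l+1}$, put $u_\nu=\log(x_\nu/2^l)$. For large $l$ this lies in $[-1,1]$.

Fix $\sigma_+<\vartheta^*<\vartheta_0<1$. Choose $N\in\N$ so large that $\eta=(\vartheta_0-\sigma_-)/N$ satisfies
\[
\eta\leq\vartheta_0-\vartheta^*,\qquad8\eta\leq c_0\min(2\sigma_--1,\,2-2\vartheta_0).
\]
Put $\vartheta_a=\vartheta_0-a\eta$ for $0\leq a\leq N$, so that $\vartheta_N=\sigma_-$. Large integers $l_0<l_1<\dots<l_N$ will be chosen in Step 2. We set $\theta_l=\vartheta_a$ for $l_a\leq l<l_{a+1}$, and $\theta_l=\vartheta_N$ for $l\geq l_N$. Let $\cA$ be the random set of Lemma \ref{random} with $L=l_N$, independent of $\chi$.

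\medskip\noindent\emph{Step 1: prescribing phases, and the size of the disturbance.}
For $\nu\in\cA$ take $w_\nu=v_{p_\nu}$ if $U=\widehat G$. Otherwise take for $w_\nu$ the homomorphism of Lemma \ref{val}(b), with $p=p_\nu$. For $\xi\in\R^{\cA}$ define the character
\[
e_\xi(g)=\exp\Big(i\sum_{\nu\in\cA}\xi_\nu\frac{w_\nu(g)}{w_\nu(P_\nu)}\Big).
\]
Then $Ue_\xi=U$, and by privacy $e_\xi(P_\nu)=e^{i\xi_\nu}$ for $\nu\in\cA$. Put $\psi=\chi e_{\xi(\chi)}$, where $\xi_\nu(\chi)=-\arg(b_\nu\chi(P_\nu))$. Thus
\[
b_\nu\psi(P_\nu)=|b_\nu|\qquad(\nu\in\cA).
\]
Let $\Gamma$ be generated by the $P_\nu$, $\nu\in\cA$. Multiplying $\chi$ by a character that is trivial on $\Gamma$ multiplies $\psi$ by the same character. Hence, for fixed $\cA$,
\begin{equation}\label{orth}
\EE\,\psi(g)=0\qquad(g\in G\setminus\Gamma).
\end{equation}

In each cell, split the elements of $\cA$ into three \emph{parts}. To do so, run through them in increasing order, give $\nu$ the weight $|b_\nu|$, and add it to a part of currently least weight. At every moment the three weights differ by at most $\max|b_\nu|=2^{o(l)}$. Let $V\subset\R^\cA$ be the space of vectors that are constant on each part.

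For $l\geq l_0$ and $\chi'\in\widehat G$, collect the terms of the $l$-th block outside $\cA$ in the measure
\[
\mathfrak r_{j,l}(\chi')=\sum_{\substack{\nu=(j,n)\notin\cA\\2^l\leq n<2^{l+1}}}b_\nu\chi'(P_\nu)\,\delta_{u_\nu},
\qquad\text{and put}\qquad
Y_{j,l}=\sup_{\xi\in V}\big|\mathbf m_l\big(\mathfrak r_{j,l}(\psi e_\xi)\big)\big| .
\]
We claim that for $0\leq a<N$ and all $l\geq l_0$,
\begin{equation}\label{EY}
\EE Y_{j,l}\leq C_a2^{l(\vartheta_a-3\eta)}.
\end{equation}
Here the expectation is over $\cA$ and $\chi$. The constant $C_0$ is independent of $l_0,\dots,l_N$, and for $a\geq1$ the constant $C_a$ depends on these integers only through $l_a$.

To prove this, note that $|w_\nu(P_\nu)|\leq\ord_{p_\nu}F_\nu$ is bounded by a fixed integer $C$. So for $\xi\in V$ and $2^l\leq n<2^{l+1}$,
\[
e_\xi(P_j(n))=\exp\Big(\frac{i}{C!}\sum_{\mathcal P}\xi_{\mathcal P}k_{\mathcal P}(n)\Big),
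\]
where $\mathcal P$ runs over the parts. The integers $k_{\mathcal P}(n)$ satisfy
\[
\sum_{\mathcal P}l(\mathcal P)|k_{\mathcal P}(n)|\ll\sum_{\nu\in\cA}\ord_{p_\nu}F_j(n)\,\log p_\nu\ll l .
\]
There are at most $3rl'$ parts of level $l'$. For each $\delta>0$, the number of possible vectors $(k_{\mathcal P}(n))_{\mathcal P}$ is therefore at most
\[
e^{O(\delta l)}\prod_{l'\geq1}\Big(1+2\sum_{k\geq1}e^{-\delta kl'}\Big)^{3rl'}\ll_\delta e^{O(\delta l)} .
\]
So it is $2^{o(l)}$, uniformly in all the parameters.

Split each of the $J_l$ moments according to the value of this vector. The modulus of each piece does not depend on $\xi$. By \eqref{orth}, its mean square over $\chi$ is at most $2^{o(l)}R_j(2^l)$. Hence
\[
\EE Y_{j,l}\leq2^{o(l)}\big(\EE R_j(2^l)\big)^{1/2}.
\]
Lemma \ref{coll} applies with $\theta=\vartheta_a$, and with $B=1$ if $a=0$, $B=2^{l_a}$ otherwise. It gives \eqref{EY}.

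\medskip\noindent\emph{Step 2: the targets and the choice of the levels.}
Suppose that $l_0$ has been chosen, and let $Z_j^0(z,\chi')$ be the sum of the terms of $Z_j(z,\chi')$ with $n<2^{l_0}$. Apply Lemma \ref{dens}, with $\theta=\vartheta^*$, $x_0=l_0\log2$ and a sufficiently small error, to $g_j$ and to each function $x_{(j,n)}^{-z}$ with $n<2^{l_0}$. Take linear combinations, and cut the resulting measure along the intervals $[l\log2,(l+1)\log2)$. We obtain measures $\mathfrak t_{j,l}(\chi')$ on $[0,\log2)$, depending continuously on $\chi'\in\widehat G$, such that
\begin{equation}\label{target}
\Big\|Z_j^0(\cdot,\chi')+\sum_{l\geq l_0}\cL_l\mathfrak t_{j,l}(\chi')-g_j\Big\|_K<\frac\eps2,\qquad\|\mathfrak t_{j,l}(\chi')\|\leq2^{l\vartheta^*}.
\end{equation}
They vanish from some level $l^*$ on, which is independent of $\chi'$. We require $l_1>l^*$. Then $\|\mathfrak t_{j,l}(\chi')\|\leq2^{l(\theta_l-\eta)}$ for all $l\geq l_0$.

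Consider the event
\begin{equation}\label{good}
Y_{j,l}\leq2^{l(\theta_l-\eta)}\qquad\text{for all }j\text{ and all }l\geq l_0 .
\end{equation}
For $l<l_1$ use \eqref{EY} with $a=0$. When $\theta_l=\vartheta_a$ with $a\geq1$, use \eqref{EY} with $a-1$. By Markov's inequality, \eqref{good} fails with probability at most
\[
rC_0\sum_{l\geq l_0}2^{-l\eta}+r\sum_{a=1}^NC_{a-1}\sum_{l\geq l_a}2^{-l\eta}.
\]
We choose $l_0,l_1,\dots,l_N$, in this order, so large that this is less than $\PP(U)$. We also take $l_0$ large enough for Step 3, whose constants do not depend on these integers. We can now fix a value of $\cA$ for which \eqref{good} holds on a set of $\chi\in U$ of positive measure.

\medskip\noindent\emph{Step 3: cancelling the disturbance.}
Fix $\chi\in U$ satisfying \eqref{good}. We show that $\psi e_\xi\in\mathcal E$ for some $\xi\in V$.

To the cell with indices $(j,l,h)$, $l_0\leq l<l_N$, attach the measure $\mu_{j,l,h}=\sum|b_\nu|\delta_{u_\nu}$, summed over the elements of $\cA$ in that cell. Its mass is $2^{l(\theta_l+o(1))}$. For fixed $j$ and $l$, these measures are separated as in Lemma \ref{mom}(b).

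Let $y=(y_{j,l,h})$ range over the closed polydisc $\Delta=\{|y|\leq1/6\}$. For each cell write $1+3y_{j,l,h}=\varrho e^{i\varphi}$ with $|\varphi|<\pi/2$. Give its three parts the angles
\[
\varphi+\arccos(\varrho/2),\qquad\varphi-\arccos(\varrho/2),\qquad\pi .
\]
This defines a continuous map $y\mapsto\xi(y)\in V$, and the three phases of the cell have average $y_{j,l,h}$. Put $\psi_y=\psi e_{\xi(y)}$.

Because the parts are balanced, the partial sums of $b_\nu\psi_y(P_\nu)-y_{j,l,h}|b_\nu|$ over the elements of $\cA$ in a cell are at most $2^{o(l)}$ in modulus. By summation by parts, for $l_0\leq l<l_N$ the $l$-th block of $Z_j(\cdot,\psi_y)$ equals
\begin{equation}\label{block}
\cL_l\Big(\sum_hy_{j,l,h}\mu_{j,l,h}+\mathfrak r_{j,l}(\psi_y)\Big)+O(2^{-l/2})\qquad\text{on }K .
\end{equation}

Define $\Phi(y)=(\Phi_{j,l,h}(y))$ by the linear systems
\[
\mathbf m_l\Big(\sum_h\Phi_{j,l,h}(y)\mu_{j,l,h}\Big)=\mathbf m_l\big(\mathfrak t_{j,l}(\psi_y)-\mathfrak r_{j,l}(\psi_y)\big).
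\]
The right side has norm at most $2\cdot2^{l(\theta_l-\eta)}$, and $60^{J_l}=2^{o(l)}$. Lemma \ref{mom}(b) gives
\[
|\Phi_{j,l,h}(y)|\leq2^{l(-\eta+o(1))}\leq1/6 .
\]
So $\Phi$ is a continuous map from $\Delta$ to itself. By Brouwer's theorem it has a fixed point $y$.

For this $y$ and $l_0\leq l<l_N$, Lemma \ref{mom}(a) and \eqref{block} show that the $l$-th block of $Z_j(\cdot,\psi_y)$ is $\cL_l\mathfrak t_{j,l}(\psi_y)+O(2^{-l/2})$. For $l\geq l_N$ the block is $\cL_l\mathfrak r_{j,l}(\psi_y)$. This is $O(2^{-l\eta})$ by Lemma \ref{mom}(a) and \eqref{good}, since then $\theta_l=\sigma_-$. With \eqref{target} we obtain
\[
\|Z_j(\cdot,\psi_y)-g_j\|_K\leq\frac\eps2+O(2^{-l_0\eta})<\eps .
\]
Also $\psi_y\in U$. Hence $\psi_y\in\mathcal E$.

\medskip\noindent\emph{Step 4: return to Haar measure.}
We have shown that, for $\chi$ in a set of positive measure, there is $\xi\in\R^\cA$ with $\chi e_\xi\in\mathcal E$.

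The set $\cA$ is fixed and finite, so the vector $(w_\nu(P_j(n)))_{\nu\in\cA}$ takes $O(l^{|\cA|})$ values on the $l$-th block. Split the block according to this vector, and use orthonormality and Lemma \ref{mom}(a). We find that the supremum over $\xi\in\R^\cA$ of the norm on $K$ of the $l$-th block of $Z_j(\cdot,\chi e_\xi)$ has expectation at most $2^{l(1/2-\sigma_-+o(1))}$. This is summable. Thus $\xi\mapsto Z_j(\cdot,\chi e_\xi)\in C(K)$ is almost surely continuous.

Consequently $\{\xi:\chi e_\xi\in\mathcal E\}$ is open and nonempty for $\chi$ in a set of positive measure. By Tonelli's theorem,
\[
\int_{\R^\cA}\PP(\chi e_\xi\in\mathcal E)\,d\xi>0 .
\]
The integrand equals $\PP(\mathcal E)$ for every $\xi$, so $\PP(\mathcal E)>0$.
\end{proof}

We can now state the main result.

\begin{theorem}\label{main}
Let $D_1,\dots,D_r$ be polynomial Dirichlet series whose polynomials satisfy (H1) and (H2). Suppose that $D_j$ is approximable in mean on a vertical strip $\Omega_j\subset\Omega(D_j)$. Then $D_1,\dots,D_r$ are jointly strongly universal in $\Omega_1,\dots,\Omega_r$.

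In particular, if the $P_j$ satisfy (H1) and (H2), then for all nonzero $Q_j\in\C[X]$ and all $\omega_j\in\R$ the series $\sum_{n\geq1}Q_j(n)e^{i\omega_jn}P_j(n)^{-s}$ are jointly strongly universal in the strips $\{1/2<d_j\Re s-\deg Q_j<1\}$.
\end{theorem}

\begin{proof}
By Mergelyan's theorem we may assume that the targets are polynomials. The approximation conditions define an open subset of $\prod_jC(K_j)$. By Proposition \ref{supp} with $U=\widehat G$, this set has positive probability for the limit law of Lemma \ref{limit}. The portmanteau theorem gives positive lower density. The last assertion follows from Lemma \ref{mean}(a).
\end{proof}

\section{Applications}\label{s3}

\subsection{A single series}\label{s31}
For $r=1$ the hypothesis (H2) is empty.

\begin{corollary}\label{single}
Let $D(s)=\sum a_nP(n)^{-s}$ be a polynomial Dirichlet series, where $P$ is not of the form $c(X+\rho)^d$ with $\rho\in\Q$. Then $D$ is strongly universal in each strip given by Lemma \ref{mean}. If $\sigma_1<\sigma_2$ lie in such a strip and $a\in\C$, the equation $D(s)=a$ has $\gg T$ solutions with $\sigma_1<\Re s<\sigma_2$ and $0<\Im s<T$, for large $T$.
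\end{corollary}

\begin{proof}
The first assertion is Theorem \ref{main}. For the second, take a closed disc of centre $s_0$ and radius $\eps$ in $\{\sigma_1<\Re s<\sigma_2\}$, and approximate $a+s-s_0$ on it to within $\eps$. By Rouch\'e's theorem, each successful $\tau$ gives a solution within distance $\eps$ of $s_0+i\tau$. Each solution accounts for a set of $\tau$ of measure at most $2\eps$.
\end{proof}

The nonzero eigenvalues of the Laplacian on the unit sphere $S^N$ are $n(n+N-1)$, $n\geq1$. Their multiplicities $\binom{n+N}{N}-\binom{n+N-2}{N}$ are the values of a polynomial of degree $N-1$. This gives the following.

\begin{corollary}
For every $N\geq2$, the spectral zeta function of $S^N$ is strongly universal in $\{N/2-1/4<\Re s<N/2\}$. It has $\gg T$ zeros up to height $T$ in every open vertical substrip.
\end{corollary}

\begin{remark}{\rm
The circle behaves differently. Its spectral zeta function is $2\zeta(2s)$, which has only $o(T)$ zeros up to height $T$ in each closed substrip of $\{1/4<\Re s<1/2\}$. It corresponds to the excluded polynomial $P=X^2$.}
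\end{remark}

\subsection{Hurwitz zeta functions}\label{s32}
Let $\alpha_1,\dots,\alpha_r\in(0,1)$ be irrational. Call two irrationals equivalent if they are related by a map $x\mapsto ux+v$ with $u\in\Q_{>0}$ and $v\in\Q$. Choose a representative in each class, and write $\alpha_j=u_j\widetilde\alpha_j+v_j$, where $\widetilde\alpha_j$ is the representative of the class of $\alpha_j$. Consider the arithmetic progressions
\[
\Lambda_j=u_j^{-1}(\alpha_j+\Z)\subset\widetilde\alpha_j+\Q .
\]

\begin{theorem}\label{hurwitz}
The following assertions are equivalent.
\begin{enumerate}[(i)]
\item The functions $\zeta(s,\alpha_1),\dots,\zeta(s,\alpha_r)$ are jointly strongly universal in $\{1/2<\Re s<1\}$.
\item There is no identity $\sum_j\gamma_j\varrho_j^s\zeta(s,\alpha_j)=0$ with $\varrho_j\in\Q_{>0}$ and $\gamma_j\in\C$ not all zero.
\item The indicator functions of $\Lambda_1,\dots,\Lambda_r$ are linearly independent.
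\end{enumerate}
Suppose that they hold. Let $\varphi_1,\dots,\varphi_m$ be pairwise non-equivalent Dirichlet characters, let $K'_k$ be compact subsets of the strip with connected complement, and let $g_k\in A(K'_k)$ have no zeros. Then the set of $\tau$ in (i) still has positive lower density if we also require $\|L(\cdot+i\tau,\varphi_k)-g_k\|_{K'_k}<\eps$ for all $k$.
\end{theorem}

\begin{proof}
An identity as in (ii) with $\gamma_1\neq0$ prevents the approximation of the targets $1,0,\dots,0$ at a single point. So (i) implies (ii). Since
\[
u_j^s\zeta(s,\alpha_j)=\sum_{x\in\Lambda_j,\ x>0}x^{-s},
\]
(ii) implies (iii).

Assume (iii), and choose $q\in\N$ with $qu_j\in\N$ for all $j$. Each $\Lambda_j$ is a finite union of cosets of $q\Z$. Let $\beta_h+q\Z$, with $0<\beta_h<q$, be the distinct cosets that occur. Put $P_h(X)=q(X-1)+\beta_h$ and $D_h(s)=\sum_{n\geq1}P_h(n)^{-s}$. Then
\begin{equation}\label{dec}
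\zeta(s,\alpha_j)=u_j^{-s}\sum_hM_{jh}D_h(s),
\end{equation}
where the incidence matrix $(M_{jh})$ has rank $r$ by (iii).

The $P_h$ satisfy (H1), since the $\beta_h$ are irrational. To check (H2), suppose that $P_h(uX+v)=\gamma P_{h'}(X)$, with $u,v$ as in (H2). Then $u,v\in\Q$, $\gamma=u$ and $\beta_h-u\beta_{h'}\in\Q$. So $\beta_h$ and $\beta_{h'}$ are equivalent. Both differ from the representative of their class by a rational number, which forces $u=1$. Then $v\in\Z$, so $\beta_h\equiv\beta_{h'}\pmod q$ and $h=h'$.

We prove (i) together with the last assertion. By Mergelyan's theorem we may assume that the targets $f_j$ are polynomials and that all the $K_j$ are equal to one rectangle $K$.

Each $L(s,\varphi_k)$ is a linear combination of series $\sum e^{i\omega n}n^{-s}$. So Lemmas \ref{mean} and \ref{limit} apply jointly to the $L(s,\varphi_k)$ and the $D_h$. The joint universality theorem for Dirichlet $L$-functions \cite{Bag,Gon} states that the inequalities $\|L(\cdot+i\tau,\varphi_k)-g_k\|_{K'_k}\leq\eps/2$ hold simultaneously on a set of positive lower density. By the portmanteau theorem, the corresponding event $U_0\subset\widehat G$ has positive measure. It depends only on the restriction of $\chi$ to $\Q_{>0}$.

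Choose $\delta>0$ with $\delta\|f_j\|_K<\eps/2$ for all $j$. By compactness, there are complex numbers $z_j$ of modulus one such that
\[
U=\{\chi\in U_0:\ |\chi(u_j)-z_j|<\delta\ \text{for all }j\}
\]
has positive measure. Since $(M_{jh})$ has rank $r$, there are entire functions $f^*_h$ with
\[
\sum_hM_{jh}f^*_h(s)=\overline{z_j}\,u_j^sf_j(s)\qquad(1\leq j\leq r).
\]
Apply Proposition \ref{supp} to $U$ and the targets $f_h^*$, and then Lemma \ref{limit}. For any $\eps'>0$ we obtain a set of $\tau$ of positive lower density on which, for all $j,h,k$,
\[
|u_j^{-i\tau}-z_j|<\delta,\qquad\|D_h(\cdot+i\tau)-f_h^*\|_K<\eps',\qquad\|L(\cdot+i\tau,\varphi_k)-g_k\|_{K'_k}<\eps .
\]
For these $\tau$, \eqref{dec} gives $\zeta(s+i\tau,\alpha_j)=u_j^{-i\tau}\overline{z_j}f_j(s)+O(\eps')$ on $K$. This is within $\eps$ of $f_j(s)$ when $\eps'$ is small.
\end{proof}

\begin{corollary}
Let $\alpha_1\neq\alpha_2$ be irrational numbers in $(0,1)$. Then $\zeta(s)$, $\zeta(s,\alpha_1)$ and $\zeta(s,\alpha_2)$ are jointly universal in $\{1/2<\Re s<1\}$, with a zero-free target for $\zeta(s)$ and arbitrary targets for the other two functions. The same holds for $\zeta(s)$ together with any finite family of Hurwitz zeta functions whose parameters are pairwise inequivalent irrationals in $(0,1)$.
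\end{corollary}

\begin{proof}
The equality $\Lambda_1=\Lambda_2$ would force $u_1=u_2$ and $\alpha_1\equiv\alpha_2\pmod1$. Two distinct nonempty sets have linearly independent indicator functions, so (iii) holds. For pairwise inequivalent parameters the $\Lambda_j$ are disjoint, and (iii) holds again.
\end{proof}

\end{document}
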